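\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{rema}[subsection]{Remark}

\def\gm{\mathbf G_{\mathrm m}}
\def\C{\mathbf C}\def\R{\mathbf R}\def\Q{\mathbf Q}
\def\Z{\mathbf Z}\def\P{\mathbf P}
\def\Qb{\overline{\mathbf Q}}
\def\kab{k^{\mathrm{ab}}}
\def\hh{\widehat h}
\def\norm#1{\left\|#1\right\|}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}
\let\eps\varepsilon\let\phi\varphi
\let\leq\leqslant\let\geq\geqslant

\title[Small points over the maximal abelian extension]
{Small points on semi-abelian varieties\\ over the maximal abelian extension}
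\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the equidistribution and Bogomolov theorems for semi-abelian
varieties from a number field to its maximal abelian extension $K$.
Galois orbits are taken over $K$, and the points need only be small modulo
the division group of the $K$-rational points. We give a necessary and
sufficient condition for equidistribution, in measure with respect to the
embedding of $K$. The main step is a lower bound for the height of a
non-torsion point which is polynomial in its degree over $K$. It assumes
neither complex multiplication nor isotriviality.
\end{abstract}

\maketitle

\section*{Introduction}

This paper studies how much of the Galois group is needed to distribute a
point of small height.

Let $k\subset\Qb\subset\C$ be a number field and
$0\to\gm^t\to G\xrightarrow{\pi}A\to0$ a semi-abelian variety over $k$. We
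take $k$ large enough that the torus is split, as written, and that all
endomorphisms of $A$ are defined over $k$. A \emph{subgroup} of $G$ means an
algebraic subgroup $H$ defined over $k$, and $H^\circ$ is its identity
component. Let $\hh$ be a normalized height on $G$ in the sense of
Chambert-Loir \cite{CL}. Let $G^c$ be the maximal compact subgroup of $G(\C)$
and $\mu_G$ its Haar probability measure.

Put $\Gamma=\Gal(\Qb/k)$, with Haar probability measure $d\gamma$. We say
that a sequence of non-empty finite sets $\Sigma_n\subset G(\Qb)$ is
\emph{equidistributed} if, for every bounded continuous function $f$ on
$G(\C)$,
\[
\int_\Gamma\Bigl|\frac1{\Card\Sigma_n}\sum_{y\in\Sigma_n}f(\gamma y)
-\int f\,d\mu_G\Bigr|\,d\gamma\longrightarrow0 .
\]
The absolute value is inside the integral: each individual set
$\gamma\Sigma_n$ must be well distributed, apart from a proportion of the
$\gamma$ which tends to $0$. For orbits under $\Gamma$ this is the usual
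notion.

Now let $K$ be the maximal abelian extension $\kab$ of $k$, or a finite
extension of it. Write $O_K(x)$ for the orbit of $x\in G(\Qb)$ under
$\Gal(\Qb/K)$, and set
\[
\Lambda=\{y\in G(\Qb)\,;\ my\in G(K)\text{ for some }m\geq1\},\qquad
\delta(x)=\inf_{y\in\Lambda}\hh(x-y).
\]
Thus $\delta\leq\hh$. The group $\Lambda$ has infinite rank already when $G$
is $\gm$ or an elliptic curve.

\begin{theo*}
For every semi-abelian variety $G$ as above, the following hold.

{\normalfont\bfseries\medskip\noindent a) Equidistribution over $K$:}
let $(x_n)$ be a sequence in $G(\Qb)$ with $\delta(x_n)\to0$. The sets
$O_K(x_n)-x_n$ are equidistributed if and only if, for every subgroup
$H\neq G$, only finitely many terms $x_n$ have a $K$-rational image in $G/H$.
If $\hh(x_n)\to0$, the same condition is necessary and sufficient for the
orbits $O_K(x_n)$ themselves to be equidistributed.

{\normalfont\bfseries\medskip\noindent b) Subvarieties at distance zero from
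$\Lambda$:}
for an irreducible closed subvariety $X$ of $G_{\Qb}$, the following are
equivalent:
\begin{enumerate}
\item for every $\eps>0$, the points with $\delta(x)<\eps$ are Zariski dense
in $X$;
\item $X\cap\Lambda$ is Zariski dense in $X$;
\item there is a subgroup $H$ with $X+H^\circ=X$ such that the $K$-rational
points are Zariski dense in the image of $X$ in $G/H$.
\end{enumerate}

{\normalfont\bfseries\medskip\noindent c) A uniform gap around $\Lambda$:}
fix a projective embedding of $G$ and an integer $\Delta$. There are
$\eps>0$ and a finite set $\mathscr H$ of subgroups with the following
property. Let $X\subset G_{\Qb}$ be cut out by forms of degree at most
$\Delta$ over an extension of $K$ of degree at most $\Delta$. If
$x\in X(\Qb)$ and $\delta(x)<\eps$, then there is $H\in\mathscr H$ such that
$x+H^\circ\subset X$ and the image of $x$ in $G/H$ is $K$-rational.
\end{theo*}

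For example, if $X$ is a curve of genus at least $2$ in its Jacobian, there
are $\eps>0$ and $m\geq1$ such that every point $x$ of $X$ satisfies
$\delta(x)\geq\eps$ or $mx\in G(K)$.

Recall that a sequence is \emph{strict} if every subgroup other than $G$
contains only finitely many of its terms. Suppose that no quotient of $G$ is
$\gm$ or a non-zero abelian variety with complex multiplication. Then
\emph{every} strict sequence with $\hh(x_n)\to0$ has equidistributed orbits
over $\kab$ (Corollary~\ref{coro:strict}). On the other hand, part~a) becomes
false if one fixes the embedding of $K$, or if $K$ is an arbitrary algebraic
extension of $k$ (Remark~\ref{rema:false}).

Over a number field, equidistribution of small points is due to Szpiro, Ullmo
and Zhang \cite{SUZ,U,Z98} for abelian varieties and to Bilu \cite{Bi} for
tori. Chambert-Loir \cite{CL} proved it, together with the Bogomolov
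conjecture, for isotrivial semi-abelian varieties. The isotriviality
hypothesis was removed by David and Philippon \cite{DP} for the Bogomolov
conjecture and by K\"uhne \cite{Ku} for equidistribution. Points close to a
group of \emph{finite} rank were treated by Poonen \cite{Po}, Zhang
\cite{Z00} and R\'emond \cite{Re}. More recent work allows test functions
with certain logarithmic singularities \cite{BaSo}, or lets $G$ vary
\cite{Hu,HLY}. In these equidistribution theorems the orbits are taken over a
number field. We use K\"uhne's theorem and do not reprove it.

Over $\kab$ Northcott's theorem fails. Our substitute for it is the inequality
\begin{equation}\tag{$\star$}\label{star}
\hh(x)\geq c\,[\kab(x):\kab]^{-\kappa}
\qquad\text{for every non-torsion }x\in G(\Qb),
\end{equation}
where $c>0$ is independent of $x$ and $\kappa$ depends only on $\dim A$
(Theorem~\ref{theo:lehmer}). For $\gm$ it is due to Amoroso and Dvornicich
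\cite{AD} in degree one, and to Amoroso and Zannier \cite{AZ} in general. For
abelian varieties with complex multiplication, see Ratazzi \cite{Ra} and
Carrizosa \cite{Ca}. Their exponents are far better than ours. For an
arbitrary abelian variety, Baker and Silverman \cite{BS} proved the case of
degree one. To our knowledge \eqref{star} is new for general abelian varieties
and for non-isotrivial extensions.

The proof of \eqref{star} follows the division of \cite{AD,BS} into an
unramified and a ramified case, and uses the characteristic polynomial of
Frobenius as in \cite{BS}. Two difficulties arise because the Galois group
acting on $x$ is no longer abelian.
\begin{itemize}
\item A congruence between conjugates of $x$ holds at only a fraction of the
places above a given prime. An interpolation determinant converts this into a
height bound with polynomial loss.
\item The congruent conjugates may differ by a torsion point, which gives no
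information. We remove the torsion by applying a polynomial in a Galois
homothety, and then use a linear recurrence to show that enough ramification
survives.
\end{itemize}
The passage from \eqref{star} to the theorem is shorter. As in \cite{Po,Z00},
it considers differences of conjugates. For equidistribution on average over
the embeddings in the multiplicative case, see also Amoroso and
Plessis \cite{AP}.

One would like to replace $\kab$ by $\kab(G_{\mathrm{tors}})$ when $G$ is an
abelian variety. We do not achieve this. Our method would need a lower bound
for heights over the field of all torsion points, of the kind proved by
Habegger \cite{Ha} for elliptic curves over $\Q$. Nor does our proof compute
$\eps$ and $\mathscr H$.

\medskip
In \S\,\ref{s:prelim} we fix notation and state the main results that we
borrow. Inequality \eqref{star} is proved in \S\,\ref{s:close} and
\S\,\ref{s:lehmer}, and torsion points are treated in \S\,\ref{s:torsion}.
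In \S\,\ref{s:equi} we give an equidistribution criterion for finite sets,
and in \S\,\ref{s:proof} we prove the theorem. The appendix contains a lemma
on ramification.

\section{Preliminaries on heights and reduction}\label{s:prelim}

\subsection{Subgroups and conjugates}\label{ss:sub}
Put $g=\dim A$. A connected algebraic subgroup of $G_{\Qb}$ is determined by
its maximal torus and its image in $A$, because an abelian variety has no
non-zero homomorphism to a torus. It is therefore defined over $k$. There are
countably many algebraic subgroups, and each lies in a subgroup
$[m]^{-1}H^\circ$ of the same dimension, defined over $k$. Our hypothesis on
$k$ passes to powers, connected subgroups and quotients of $G$.

Every sequence in $G(\Qb)$ has a subsequence which, after multiplication by a
fixed positive integer, is strict in some connected subgroup. To see this,
take a subgroup of minimal dimension containing infinitely many terms.

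Put $\Gamma'=\Gal(\Qb/\kab)$. All the conjugates of an element
$\alpha\in\Gamma$ lie in $\alpha\Gamma'$. Hence, for an element $y$ of any
$\Gamma$-set,
\begin{equation}\label{eq:conj}
\Card\{\gamma^{-1}\alpha\gamma y\,;\ \gamma\in\Gamma\}\leq\Card(\Gamma'y).
\end{equation}

\subsection{Heights}\label{ss:heights}
Over a local field containing $k$, the logarithms of the absolute values of
the coordinates of $\gm^t$ extend uniquely to a continuous homomorphism
$\lambda$ from the points of $G$ to $\R^t$. Let $h_T(x)$ be the sum, over all
places and with the usual absolute weights, of the $\ell^1$-norms
$|\lambda(x)|$. Let $\hh_A$ be the N\'eron--Tate height of a symmetric ample
line bundle. We take
\[
\hh(x)=\hh_A(\pi x)+h_T(x),\qquad \norm x=\hh_A(\pi x)^{1/2}+h_T(x).
\]
This $\hh$ is the normalized height of \cite[\S\,3]{CL} for
$\gm^t\subset(\P^1)^t$ and its boundary divisor. It vanishes exactly on the
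torsion points. So $\norm\cdot$ is a $\Gamma$-invariant norm on
$G(\Qb)\otimes\Q$. We write $\bar x$ for the class of $x$ in this space.

We have $\hh(x+y)\leq2\hh(x)+2\hh(y)$, and therefore
\begin{equation}\label{eq:diff}
\hh(y-y')\leq4\delta(x)\qquad\text{for }y,y'\in O_K(x).
\end{equation}
For a homomorphism $\phi$ of semi-abelian varieties we have
$\hh(\phi x)\ll\hh(x)$, hence $\delta(\phi x)\ll\delta(x)$. If $\phi$ has
finite kernel, then also $\hh(x)\ll\hh(\phi x)$. Finally, at any fixed place
of $\Qb$,
\begin{equation}\label{eq:lambda}
\int_\Gamma|\lambda(\gamma x)|\,d\gamma\leq[k:\Q]\,h_T(x).
\end{equation}
At the complex place, $G^c=\ker\lambda$ and $G(\C)=G^c\times\R^t$. The group
$G^c$ is a real torus and is Zariski dense in $G$.

\subsection{Reduction}\label{ss:red}
Call a place $v$ of $k$ \emph{good} if $k_v=\Q_p$ with $p\geq3$ and $A$ has
good reduction at $v$. Given such a place, fix an embedding
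$\Qb\subset\Qb_p$ inducing it, and normalize the valuation by $\ord p=1$.
Then $G$ extends to an extension $\mathscr G$ of an abelian scheme over
$\Z_p$ by $\gm^t$. For every algebraic extension $E$ of $\Q_p$,
\begin{equation}\label{eq:dec}
G(E)=\gm^t(E)+\mathscr G(\mathscr O_E).
\end{equation}
A point is integral, that is, lies in $\mathscr G(\mathscr O_E)$, exactly
when $\lambda$ vanishes on it.

If $z\in G(\Qb_p)$ is integral and reduces to the origin, let $\nu(z)$ be the
least valuation of its formal parameters. Otherwise put $\nu(z)=0$. For
$a>0$, the points with $\nu\geq a$ form a group. For $z\in G(\Qb)$, set
\[
\theta(z)=\int_\Gamma\min(1,\nu(\gamma z))\,d\gamma .
\]

We shall use the following three theorems.

\begin{theo}[K\"uhne {\cite[Theorem 1]{Ku}}]\label{theo:kuhne}
Let $(x_n)$ be a strict sequence in $G(\Qb)$ with $\hh(x_n)\to0$. At every
place of $k$, the uniform probability measures on the orbits $\Gamma x_n$
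converge weakly to the canonical probability measure of $G$.
\end{theo}

At the complex place this measure is $\mu_G$. At a good place the canonical
metric comes from the $(\P^1)^t$-compactification $\overline{\mathscr G}$ of
$\mathscr G$, whose special fibre is smooth and geometrically irreducible. The
measure is then the Dirac mass at the Berkovich point which reduces to the
generic point of that fibre \cite{CL06}.

\begin{theo}[Serre; see {\cite[Th\'eor\`eme 3]{Wi}}]\label{theo:serre}
There is an integer $e\geq1$ such that, for every $u\in\widehat\Z^\times$,
some element of $\Gamma$ acts on $A_{\mathrm{tors}}$ as multiplication by
$u^e$.
\end{theo}

\begin{theo}[a case of Philippon's zero estimate
{\cite[Th\'eor\`eme 2.1]{Ph}}]\label{theo:zero}
Let $B$ be a simple abelian variety of dimension $b$ over $\Qb$, with a
symmetric very ample line bundle $\mathscr L$. Let $\Sigma\subset B(\Qb)$ be
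a finite set containing $0$. If a non-zero section of $\mathscr L^m$ vanishes
on $\Sigma+\dots+\Sigma$ ($b$ terms), then
$\Card\Sigma\ll_{B,\mathscr L}m^b$.
\end{theo}

The same bound holds if the section vanishes on a translate of this set.
Indeed, translate the section and multiply it by its opposite translate. By
the theorem of the square, the result is a section of $\mathscr L^{2m}$.

\section{Points which are often close to the origin}\label{s:close}

Fix surjections from $A$ onto geometrically simple abelian varieties, finite
in number and with finite common kernel. Fix a symmetric projectively normal
embedding of each of these varieties. Choose a good place $v$ at which these
embeddings extend to the abelian schemes, with $p$ so large that
\begin{equation}\label{eq:p}
(1+p^{-1})(1+p^{-1/2})^{2g}<2 .
\end{equation}
In this section and the next, implied constants depend only on $k$, $G$,
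$\hh$ and these choices.

\begin{prop}\label{prop:close}
Every non-torsion point $z\in G(\Qb)$ satisfies
$\norm z\gg\theta(z)^{2g+4}$.
\end{prop}

\begin{proof}
Put $\theta=\theta(z)$. We may assume $0<\theta\leq1$.

\medskip\noindent\emph{First case: $\pi z$ is not torsion.}
Its image $w$ in one of the chosen simple quotients $B$ is not torsion, and
$\theta(w)\geq\theta$. Put $b=\dim B$. We use functions of the pair
$(\xi,N\xi)$, a classical device in transcendence proofs of height bounds
(compare Masser \cite{Ma}).

Let $m\geq1$, and let $(F_a)$ be a basis of $H^0(B,\mathscr L^m)$ made of
monomials. For a suitable integer $N$ with $N^2\asymp m$, the sections
\[
F_a(\xi)F_{a'}(N\xi)
\]
of $\mathscr L^{m(1+N^2)}$ are linearly independent. Indeed, suppose that
$\sum_aF_a(\xi)F'_a(N\xi)=0$ with $F'_a\in H^0(B,\mathscr L^m)$. For each
$\eta\in B(\Qb)$, the section $\sum_aF'_a(\eta)F_a$ vanishes on a coset of
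$B[N]$. If $N^2/m$ exceeds a constant, this section is zero by
Theorem~\ref{theo:zero}. Hence all the $F'_a$ are zero.

The number of these sections is $R\asymp m^{2b}$, and $R\geq2$. By
Theorem~\ref{theo:zero} again, there is $M\ll m^{2b}$ such that no non-zero
linear combination of them vanishes at all of $0,w,\dots,Mw$. We can therefore
choose $R$ of these multiples, $w_1,\dots,w_R$, such that
\[
V=\det\bigl(F_a(w_j)F_{a'}(Nw_j)\bigr)_{(a,a'),j}\neq0 .
\]
Here we have chosen projective coordinates for all the points involved.

At each place, divide $|V|$ by the product of the $m$-th powers of the maximum
norms of these $2R$ coordinate vectors. The quotient is at most $R!$ at an
infinite place and at most $1$ at a finite place.

Now suppose that $\nu(\gamma w)>0$, and normalize to $1$ a coordinate which is
a $v$-adic unit at the origin. The entries of the conjugate determinant are
the values of $R$ power series in $\Z_p[[T_1,\dots,T_b]]$ at $R$ points whose
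coordinates have valuation at least $\nu(\gamma w)$. When the determinant is
expanded, only families of $R$ distinct monomials contribute, and the sum of
their degrees is $\gg R^{1+1/b}$. So its valuation is
$\gg\nu(\gamma w)R^{1+1/b}$.

The Weil height on $B$ differs from $\hh_B$ by a bounded function. The product
formula thus gives
\[
\theta R^{1+1/b}\ll R\log R+Rm\bigl(1+N^2M^2\hh_B(w)\bigr).
\]
Hence $\theta m\leq C(1+m^{4b+1}\hh_B(w))$ for a constant $C$. With
$m=\lceil2C/\theta\rceil$ we get $\hh_B(w)\gg\theta^{4b+1}$, so that
$\norm z\gg\theta^{2g+1}$.

\medskip\noindent\emph{Second case: $\pi z$ is torsion.}
Some conjugate of $\pi z$ has $\nu\geq\theta$. In a commutative formal group
over $\Z_p$ one has $\nu(p\xi)\geq\min(\nu(\xi)+1,p\nu(\xi))$, and the group
$\{\nu\geq1\}$ is torsion-free because $p\geq3$. So $\pi z$ is killed by a
power $N$ of $p$ with $N\leq p/\theta$.

Then $Nz\in\gm^t(\Qb)$. One of its coordinates $\alpha$ is not a root of
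unity, and $\theta(\alpha)\geq\theta$. For $R\geq2$, apply the product
formula to
\[
\det(\alpha^{ij})_{0\leq i,j<R}=\prod_{i<j}(\alpha^j-\alpha^i).
\]
We obtain $\theta R^2\ll R\log R+R^3h(\alpha)$, where $h$ is the Weil height.
Taking $R=\lceil C\theta^{-2}\rceil$ with $C$ large gives
$h(\alpha)\gg\theta^3$. Therefore $\norm z\geq h(\alpha)/N\gg\theta^4$.
\end{proof}

\section{A lower bound for the height over $\kab$}\label{s:lehmer}

\begin{theo}\label{theo:lehmer}
There is $c>0$ such that every non-torsion point $x\in G(\Qb)$ satisfies
\[
\hh(x)\geq c\,[\kab(x):\kab]^{-\kappa},
\]
where $\kappa=2+20(4g'+3)(g'+2)$ and $g'=\max(g,1)$.
\end{theo}

Enlarging $k$ can only decrease the degree in this statement, so it holds for
every semi-abelian variety over every number field. Multiplying $G$ by an
elliptic curve if necessary, we assume $g\geq1$. Put $D=[\kab(x):\kab]$ and
$d=D^5$. By Proposition~\ref{prop:close}, and since
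$\hh(x)\gg\min(1,\norm x)^2$, it suffices to construct a non-torsion point $z$
with
\begin{equation}\label{eq:goal}
\norm z\ll D\norm x,\qquad\theta(z)\gg d^{-4g-3}.
\end{equation}

Call a polynomial $\sum a_jT^j\in\Z[T]$ \emph{dominated} if
$|a_0|>\sum_{j\geq1}|a_j|$. This holds as soon as its roots $r$ satisfy
$\prod(1+|r|^{-1})<2$. For such a polynomial and any conjugates $y_j$ of a
point $y$, the triangle inequality gives
\begin{equation}\label{eq:dom}
\norm y\leq\norm{\textstyle\sum a_jy_j}
\leq\bigl(\textstyle\sum|a_j|\bigr)\norm y .
\end{equation}

\begin{lemm}\label{lemm:psi}
There are $\sigma\in\Gamma$ and a dominated polynomial
$\Psi=\sum_{j=0}^4a_jT^j$ such that $\Psi(\sigma)$ kills $G_{\mathrm{tors}}$.
\end{lemm}

\begin{proof}
Apply Theorem~\ref{theo:serre} with $u_2=5$ and $u_\ell=4$ for $\ell$ odd. By
the Weil pairing, the resulting element $\sigma$ acts on roots of unity
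through $u^{2e}$. On $\ell$-primary torsion, $\sigma-u_\ell^e$ maps $G$ into
the torus, and $\sigma-u_\ell^{2e}$ kills the torus. So we may take
\[
\Psi=(T-4^e)(T-4^{2e})(T-5^e)(T-5^{2e}).
\]
It is dominated, since
$\frac54\cdot\frac{17}{16}\cdot\frac65\cdot\frac{26}{25}<2$.
\end{proof}

\subsection{Removing the torsion}
Replace $x$ by the sum of the points of $\Gamma'x$ which have the same class
as $x$ modulo torsion. This multiplies $\bar x$ by a positive integer at most
$D$, which accounts for the factor $D$ in \eqref{eq:goal}. We now have
$\Card(\Gamma'\bar x)\leq D$, and
\begin{equation}\label{eq:stab}
\text{every element of $\Gamma'$ which fixes $\bar x$ fixes $x$.}
\end{equation}
Let $k(\bar x)$ be the fixed field of the stabilizer of $\bar x$ in $\Gamma$,
and put $L=k(\bar x)\cap\kab$. Since $L/k$ is Galois, each field
$k(\gamma\bar x)$ contains $L$ and has degree at most $D$ over it. Set
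\[
y=\Psi(\sigma)x .
\]
By \eqref{eq:dom}, $y$ is not torsion and $\norm y\ll\norm x$.

\begin{lemm}\label{lemm:field}
Every conjugate of $y$ has degree at most $d$ over $L$.
\end{lemm}

\begin{proof}
Let $\tau\in\Gamma$ fix $\sigma^j\bar x$ for $0\leq j\leq4$. Then
$\tau x=x+\xi$ with $\xi$ torsion. The commutator
$\tau^{-1}\sigma^{-j}\tau\sigma^j$ lies in $\Gamma'$ and fixes $\bar x$, so it
fixes $x$ by \eqref{eq:stab}. Thus $\tau\sigma^jx=\sigma^j(x+\xi)$, and
$\tau y=y+\Psi(\sigma)\xi=y$.

So $y$ is rational over the compositum of the five fields
$k(\sigma^j\bar x)$, which has degree at most $D^5$ over $L$. The same bound
holds for its conjugates because $L/k$ is Galois.
\end{proof}

Let $F$ be the maximal unramified extension of $\Q_p$ and $F_m=F(\mu_{p^m})$.
By the local Kronecker--Weber theorem there is a least $m\geq1$ with
$L\subset F_m$.

\subsection{The case $m=1$}
Let $\phi\in\Gal(\Qb_p/\Q_p)$ lift the $p$-th power map, and regard it as an
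element of $\Gamma$. Let $\Phi$ be the product of $T-p$ and the characteristic
polynomial of Frobenius on the reduction of $A$. It has degree $2g+1$ and
kills the Frobenius endomorphism of the special fibre of $\mathscr G$. It is
dominated, by \eqref{eq:p} and Weil's bound. For $\gamma\in\Gamma$, put
\[
z_\gamma=\gamma^{-1}\Phi(\phi)\gamma y .
\]
By \eqref{eq:dom}, $z_\gamma$ is not torsion and $\norm{z_\gamma}\ll\norm y$.
By \eqref{eq:conj}, it takes at most $d^{2g+1}$ values.

By Lemma~\ref{lemm:field}, $\gamma y$ is defined over a field of ramification
index at most $pd$. If it is not integral, then
$|\lambda(\gamma y)|\geq(\log p)/pd$ by \eqref{eq:dec}. If this happens for at
least half of the $\gamma$, then \eqref{eq:lambda} gives $\norm y\gg1/d$,
which already proves the theorem.

We may therefore suppose that $\gamma y$ is integral for at least half of the
$\gamma$. For these, $\gamma z_\gamma=\Phi(\phi)\gamma y$ reduces to the
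origin. It is a combination of $2g+2$ conjugates of $y$, so it is defined over
a field of ramification index at most $pd^{2g+2}$. Hence
$\nu(\gamma z_\gamma)\geq1/(pd^{2g+2})$. One of the values $z$ of $z_\gamma$
therefore satisfies $\theta(z)\geq1/(2pd^{4g+3})$, which gives
\eqref{eq:goal}.

\subsection{The case $m\geq2$}
Apply Lemma~\ref{lemm:ram} to a finite Galois extension of $F$ which contains
$F_m$ and over which all conjugates of $y$ are rational. Extend the resulting
automorphism to $\Qb_p$ and restrict it to $\Qb$. We obtain $\rho\in\Gamma$
which is non-trivial on $L$, by the minimality of $m$, and which satisfies
\begin{equation}\label{eq:cong}
\nu(\rho\gamma y-\gamma y)\geq\frac1{pd}
\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
This time put $z_\gamma=\gamma^{-1}\rho\gamma y-y$. It takes at most $d$
values, and $\norm{z_\gamma}\leq2\norm y$.

\begin{lemm}
The set $\Omega$ of those $\gamma$ for which $z_\gamma$ is not torsion has
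measure at least $1/(4D)$.
\end{lemm}

\begin{proof}
Put $u(\gamma)=\rho\gamma\bar x-\gamma\bar x$. It is non-zero, because $\rho$
is non-trivial on $L\subset k(\gamma\bar x)$. Its norm is
$\norm{\gamma^{-1}\rho\gamma\bar x-\bar x}$, which takes at most $D$ values
by \eqref{eq:conj}. The definition of $y$ gives
\[
\gamma\bar z_\gamma=\sum_{j=0}^4a_j\,u(\gamma\sigma^j).
\]
If $\gamma\notin\Omega$, this sum is zero. As $\Psi$ is dominated, we then
have $\norm{u(\gamma\sigma^j)}>\norm{u(\gamma)}$ for some $j\in\{1,2,3,4\}$.
Such a step can be taken at most $D-1$ times in succession. So for every
$\gamma$ there is $i$ with $0\leq i\leq4(D-1)$ and $\gamma\sigma^i\in\Omega$.
Thus $\Gamma$ is covered by at most $4D$ right translates of $\Omega$.
\end{proof}

By \eqref{eq:cong}, one of the non-torsion values $z$ of $z_\gamma$ satisfies
$\theta(z)\geq1/(4pDd^2)$. This gives \eqref{eq:goal} and completes the proof
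of Theorem~\ref{theo:lehmer}.\qed

\section{Torsion points of bounded degree}\label{s:torsion}

\begin{lemm}\label{lemm:gauss}
Let $v$ be a good place and $Y$ a proper closed subset of the special fibre of
$\mathscr G$. Let $(x_n)$ be a strict sequence of torsion points of orders
prime to $p$. The measure of the set of $\gamma$ for which $\gamma x_n$
reduces into $Y$ tends to $0$.
\end{lemm}

\begin{proof}
Embed $\overline{\mathscr G}$ in a projective space over $\Z_p$. Choose a form
$P$ over $\Z_p$ which vanishes on $Y$ but not on the whole special fibre. The
function $|P|/\max_i|X_i|^{\deg P}$ is continuous and at most $1$ on the
Berkovich space. By Theorem~\ref{theo:kuhne}, its average over $\Gamma x_n$
tends to $1$. The points $\gamma x_n$ are unramified, so the function is at
most $1/p$ at those which reduce into $Y$.
\end{proof}

\begin{lemm}\label{lemm:abelian}
Suppose that $G$ has a strict sequence $(x_n)$ of torsion points, each of
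prime power order, with $[\kab(x_n):\kab]\leq D$. Then
$G_{\mathrm{tors}}\subset G(\kab)$.
\end{lemm}

\begin{proof}
Pass to a subsequence along which the prime dividing the order is constant or
tends to infinity. For all primes $p$ but at most one, the order of $x_n$ is
then prime to $p$ for large $n$. Let $v$ be a good place above such a $p$, and
let $\phi\in\Gamma$ be a Frobenius element for the embedding of
\S\,\ref{ss:red}. We show that $\phi$ commutes with $\Gamma$ on the rational
Tate module $V_\ell G$, for every $\ell\neq p$.

By \eqref{eq:conj} there is a conjugate $x'_n$ of $x_n$ such that
$\phi\gamma x_n=\gamma x'_n$ for a set of $\gamma$ of measure at least $1/D$.
After passing to a subsequence and multiplying by a fixed integer,
$(x_n,x'_n)$ is strict in a connected subgroup $Z$ of $G\times G$. Since
$(x_n)$ is strict, $\pr_1(Z)=G$.

The place $v$ is good for $Z$, whose abelian quotient is isogenous to a
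subvariety of $A^2$. The two projections extend to the models
\cite[I.2.7]{FC}. For a set of $\gamma$ of measure at least $1/D$, the point
$\gamma(x_n,x'_n)$ reduces into the closed set defined by
$\pr_2=\Fr\circ\pr_1$, where $\Fr$ is the Frobenius endomorphism. By
Lemma~\ref{lemm:gauss}, this set is the whole special fibre.

It follows that $V_\ell Z$ is the graph of $\phi$ acting on $V_\ell G$. This
graph is stable under $\Gamma$, because $Z$ is defined over $k$. So $\phi$
commutes with $\Gamma$ on $V_\ell G$, as claimed.

The places considered have density one. By Chebotarev's theorem, $\Gamma$ acts
on each $V_\ell G$ through a commutative group.
\end{proof}

The next statement is the only property of $K$ needed for the main theorem.

\begin{prop}\label{prop:rational}
For every $D$ there are $\eps>0$ and $m\geq1$ such that every $x\in G(\Qb)$
with $[K(x):K]\leq D$ and $\delta(x)<\eps$ satisfies $mx\in G(K)$.
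\end{prop}

\begin{proof}
Bounded degree over $K$ is the same as bounded degree over $\kab$.

We begin with torsion points. If the assertion fails for them, there are
torsion points $x_n$ of degree at most $D$ over $K$ with $n!\,x_n\notin G(K)$.
Replacing $x_n$ by one of its primary components, we may assume that it has
prime power order. For some $N\geq1$, a subsequence of $(Nx_n)$ is strict in a
connected subgroup. Lemma~\ref{lemm:abelian}, applied to that subgroup, gives
$Nx_n\in G(K)$ along the subsequence. This is a contradiction.

Now let $x$ be arbitrary. For $y\in O_K(x)$, the point $y-x$ has degree at
most $D^2$ over $K$, and height at most $4\delta(x)$ by \eqref{eq:diff}. If
$\eps$ is small enough, it is torsion by Theorem~\ref{theo:lehmer}. Summing
over $y$ shows that $[K(x):K]\,x$ is the sum of a point of $G(K)$ and a
torsion point. The latter is rational over $K(x)$, so the first part applies
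to it.
\end{proof}

\section{An equidistribution criterion for finite sets}\label{s:equi}

\begin{prop}\label{prop:equi}
Let $\Sigma_n\subset G(\Qb)$ be non-empty finite sets. Suppose that
\begin{itemize}
\item $\max_{y\in\Sigma_n}\hh(y)\to0$;
\item for every subgroup $H\neq G$, the proportion of pairs
$(y,y')\in\Sigma_n^2$ with $y-y'\in H$ tends to $0$.
\end{itemize}
Then the sets $\Sigma_n$ are equidistributed.
\end{prop}

\begin{proof}
By \eqref{eq:lambda}, the mean of $|\lambda(\gamma y)|$ over
$\Gamma\times\Sigma_n$ tends to $0$. So we may replace a bounded continuous
test function by its composition with the projection $G(\C)\to G^c$. By the
Stone--Weierstrass theorem, it is then enough to treat a non-trivial character
$\psi$ of $G^c$, extended trivially on $\R^t$. For such a character,
\begin{equation}\label{eq:var}
\int_\Gamma\Bigl|\frac1{\Card\Sigma_n}\sum_{y\in\Sigma_n}\psi(\gamma y)
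\Bigr|^2d\gamma
=\frac1{(\Card\Sigma_n)^2}\sum_{y,y'\in\Sigma_n}I(y-y'),
\end{equation}
where $I(z)=\int_\Gamma\psi(\gamma z)\,d\gamma$.

Let $\eta>0$. There are $\eps>0$ and finitely many subgroups $H_i\neq G$ such
that $|I(z)|\leq\eta$ whenever $\hh(z)<\eps$ and $z\notin\bigcup H_i$.
Otherwise, by enumerating the subgroups, we would find a strict sequence with
$\hh(z_n)\to0$ and $|I(z_n)|>\eta$, contrary to Theorem~\ref{theo:kuhne}.

Since $|I|\leq1$, our two hypotheses show that the upper limit of
\eqref{eq:var} is at most $\eta$. So \eqref{eq:var} tends to $0$, and the
Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{rema}\label{rema:pairs}
Let $K'$ be any algebraic extension of $k$, and let $\Sigma$ be a translate of
$O_{K'}(x)$. The proportion of pairs in $\Sigma^2$ whose difference lies in
$H$ is the inverse of the degree over $K'$ of the image of $x$ in $G/H$.
\end{rema}

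\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of a)]
Suppose that the stated condition holds, and let $H\neq G$ be a subgroup. The
degree over $K$ of the image of $x_n$ in $G/H$ tends to infinity. Otherwise
Proposition~\ref{prop:rational}, applied to $G/H$, would give an integer $m$
and infinitely many terms with a $K$-rational image in $G/[m]^{-1}H$.

By \eqref{eq:diff} and Remark~\ref{rema:pairs}, Proposition~\ref{prop:equi}
applies to $O_K(x_n)-x_n$. If $\hh(x_n)\to0$, it also applies to $O_K(x_n)$.

Conversely, suppose that infinitely many terms have a $K$-rational image in
$G/H$, with $H\neq G$. Extend a non-trivial character of $(G/H)^c$ to
$(G/H)(\C)$ as above, and let $\psi$ be its pull-back to $G(\C)$. Then
$\int\psi\,d\mu_G=0$. But for these $n$ and every $\gamma$, the function
$\psi$ is constant of modulus $1$ on $\gamma O_K(x_n)$, and likewise on
$\gamma(O_K(x_n)-x_n)$. So neither sequence is equidistributed.
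\end{proof}

\begin{proof}[Proof of c)]
Enumerate the subgroups as $H_1,H_2,\dots$ If the assertion is false, then for
each $n$ there are $X_n$ as in the statement and $x_n\in X_n(\Qb)$ with
$\delta(x_n)<1/n$, for which none of $H_1,\dots,H_n$ has the required
properties.

Among the subgroups $H$ such that infinitely many $x_n$ have a $K$-rational
image in $G/H$, choose one of minimal dimension; $H=G$ is allowed. Pass to the
corresponding subsequence. For large $n$ we must have
\begin{equation}\label{eq:notin}
x_n+H^\circ\not\subset X_n .
\end{equation}
In particular $H^\circ\neq0$.

Let $K_n$ be generated by the given field of definition of $X_n$ and by the
image of $x_n$ in $G/H^\circ$. Then $[K_n:K]\leq\Delta\,[H:H^\circ]$, and
\[
\Sigma_n:=O_{K_n}(x_n)-x_n\ \subset\ H^\circ\cap(X_n-x_n).
\]
Let $H'$ be a subgroup strictly contained in $H^\circ$. By
Proposition~\ref{prop:rational} and the minimality of $\dim H$, the degree of
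the image of $x_n$ in $G/H'$ tends to infinity over $K$, hence over $K_n$. By
Proposition~\ref{prop:equi}, the sets $\Sigma_n$ are equidistributed in
$H^\circ$. Convergence in mean gives convergence almost everywhere along a
subsequence. Using countably many test functions, we may therefore fix
$\gamma$ and assume that the uniform measures on $\gamma\Sigma_n$ converge to
$\mu_{H^\circ}$.

The addition law of $G$ is given by finitely many systems of bihomogeneous
forms. Substituting one of them into an equation of $X_n$, we obtain from
\eqref{eq:notin} a form $P_n$ of bounded degree which vanishes on $\Sigma_n$
but not on $H^\circ$. We may assume that the degree is constant. The
restrictions of the $\gamma P_n$ to $H^\circ$ are then non-zero elements of a
fixed finite-dimensional complex vector space. After scaling, a subsequence
converges to a non-zero element $P$.

The form $P$ vanishes on the support of $\mu_{H^\circ}$. This is impossible,
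since that support is Zariski dense in $H^\circ$.
\end{proof}

\begin{proof}[Proof of b)]
Clearly (2) implies (1).

Suppose that (1) holds. By c) and the irreducibility of $X$, there is a
subgroup $H$ and a Zariski dense set of points $x\in X$ which satisfy
$x+H^\circ\subset X$ and have a $K$-rational image in $G/H$. The first
condition is closed, so $X+H^\circ=X$. This proves (3).

Suppose that (3) holds. The points $x\in X$ with a $K$-rational image in $G/H$
are then Zariski dense. Take such a point, sum its conjugates over $K$, and
multiply by $[H:H^\circ]$. We get $mx+h\in G(K)$ with $m\geq1$ and
$h\in H^\circ(\Qb)$. As $H^\circ(\Qb)$ is divisible, the coset $x+H^\circ$
meets $\Lambda$. The intersection is stable under the torsion of $H^\circ$, so
it is Zariski dense in the coset. This proves (2).
\end{proof}

\begin{coro}\label{coro:strict}
Let $(x_n)$ be a strict sequence with $\hh(x_n)\to0$. The orbits $O_K(x_n)$
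fail to be equidistributed if and only if infinitely many terms have torsion
image in one quotient of $G$ which is $\gm$ or a simple abelian variety with
complex multiplication.
\end{coro}

\begin{proof}
The endomorphisms of such a quotient are defined over $k$, so its torsion
points are rational over $\kab$. By a), equidistribution then fails.

Conversely, suppose that it fails. By a), infinitely many terms have a
$K$-rational image in a non-zero quotient $G_1$. Passing to a further
quotient, we may take $G_1$ to be $\gm$ or a simple abelian variety. By
Theorem~\ref{theo:lehmer} these images are torsion for large $n$, and by
strictness they form an infinite set. Proposition~\ref{prop:rational}, applied
over $\kab$, shows that $G_1(\kab)$ has infinite torsion. By a theorem of
Zarhin \cite{Za}, a simple abelian variety with this property has complex
multiplication.
\end{proof}

\begin{rema}\label{rema:false}
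Take $G=\gm$ and $k=\Q$.

One cannot fix the embedding of $K$ in a). For $n\geq7$, let $x_n$ be a
$\lfloor\log n\rfloor$-th root of $1-e^{2\pi i/n}$. It is not a root of unity,
and its height tends to $0$. By Corollary~\ref{coro:strict}, its orbits over
$K=\Q^{\mathrm{ab}}$ are equidistributed. Yet all points of $O_K(x_n)$ have
the same modulus, which tends to $1/e$.

Nor can $K$ be an arbitrary algebraic extension. Let $K$ be the field of all
totally real numbers and, as in \cite{ADZ}, let $x_n$ be an $n$-th root of
$(2+i)/(2-i)$. Its height tends to $0$, and no positive power of it is real,
so the condition in a) holds. But all its conjugates have modulus $1$. Hence
$x_n+x_n^{-1}\in K$, and $O_K(x_n)$ has only two elements.
\end{rema}

\appendix
\section{A lemma on ramification}

We keep the notation $F$ and $F_m=F(\mu_{p^m})$ of \S\,\ref{s:lehmer}. The
following lemma comes from the usual proof of Herbrand's theorem
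\cite[Chapter IV]{Se}. We include the argument because we need a single
automorphism for all intermediate fields, whether they are Galois or not.

\begin{lemm}\label{lemm:ram}
Let $m\geq2$, and let $M$ be a finite Galois extension of $F$ containing
$F_m$. There is $\rho\in\Gal(M/F)$, inducing a generator of
$\Gal(F_m/F_{m-1})$, such that
\[
\nu(\rho y-y)\geq\frac1{p\,[E:F_m]}
\]
for every field $E$ with $F_m\subset E\subset M$ and every $y\in G(E)$.
\end{lemm}

\begin{proof}
Every finite extension $E$ of $F$ is totally ramified, so
$\mathscr O_E=\mathscr O_F[\varpi_E]$ for a uniformizer $\varpi_E$. For
$\tau\in\Gal(M/F)$, put $i(\tau)=\ord(\tau\varpi_M-\varpi_M)$. The sets
$I_s=\{\tau\,;\ i(\tau)\geq s\}$ are groups. Put $N=\Gal(M/F_m)$. Among the
lifts of a generator of $\Gal(F_m/F_{m-1})$, choose $\rho$ with $i(\rho)$
maximal. Then $i(\rho\tau)=\min(i(\rho),i(\tau))$ for all $\tau\in N$.

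Let $J=\Gal(M/E)$, and let $f$ be the minimal polynomial of $\varpi_M$ over
$E$. The coefficients of $\rho f-f$ are divisible by
$\rho\varpi_E-\varpi_E$, and hence so is $(\rho f)(\varpi_M)$. Conversely,
write $\varpi_E=q(\varpi_M)$ with $q\in\mathscr O_F[T]$. Then $f$ divides
$q-\varpi_E$. Applying $\rho$ and evaluating at $\varpi_M$ shows that
$(\rho f)(\varpi_M)$ divides $\varpi_E-\rho\varpi_E$. Therefore
\[
\ord(\rho\varpi_E-\varpi_E)=\sum_{\tau\in J}i(\rho\tau)
=\int_0^{i(\rho)}\Card(J\cap I_s)\,ds .
\]
For $E=F_m$ the left side is $1/(p-1)$. In general, with $n=[E:F_m]=[N:J]$, we
have $\Card(J\cap I_s)\geq\Card(N\cap I_s)/n$. So $\rho$ moves $\varpi_E$, and
hence every element of $\mathscr O_E$, by an element of valuation at least
$1/((p-1)n)$.

Since $m\geq2$, we have $\ord\varpi_E\leq1/(p(p-1)n)$. It follows that
$\ord(\rho\alpha/\alpha-1)\geq1/(pn)$ when $\alpha$ is $\varpi_E$ or a unit,
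and so for all $\alpha\in E^\times$. The required inequality thus holds on
$\mathscr G(\mathscr O_E)$ and on $\gm^t(E)$. By \eqref{eq:dec}, it holds on
$G(E)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADZ} F.~Amoroso, S.~David and U.~Zannier, \emph{On fields with
Property (B)}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{AD} F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height
in abelian extensions}, J. Number Theory \textbf{80} (2000).

\bibitem{AP} F.~Amoroso and A.~Plessis, \emph{Equidistribution for sets which
are not necessarily Galois stable: on a theorem of Mignotte}.

\bibitem{AZ} F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower
bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa \textbf{29}
(2000).

\bibitem{BS} M.~Baker and J.~Silverman, \emph{A lower bound for the canonical
height on abelian varieties over abelian extensions}, Math. Res. Lett.
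\textbf{11} (2004).

\bibitem{BaSo} F.~Balla\"y and M.~Sombra, \emph{Approximation of adelic
divisors and equidistribution of small points}, arXiv:2407.14978.

\bibitem{Bi} Yu.~Bilu, \emph{Limit distribution of small points on algebraic
tori}, Duke Math. J. \textbf{89} (1997).

\bibitem{Ca} M.~Carrizosa, \emph{Petits points et multiplication complexe},
Int. Math. Res. Not. (2009).

\bibitem{CL} A.~Chambert-Loir, \emph{Points de petite hauteur sur les
vari\'et\'es semi-ab\'eliennes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33}
(2000); arXiv:math/9907049.

\bibitem{CL06} A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les
espaces de Berkovich}, J. Reine Angew. Math. \textbf{595} (2006).

\bibitem{DP} S.~David and P.~Philippon, \emph{Sous-vari\'et\'es de torsion des
vari\'et\'es semi-ab\'eliennes}, C. R. Acad. Sci. Paris \textbf{331} (2000).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian
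varieties}, Springer, 1990.

\bibitem{Ha} P.~Habegger, \emph{Small height and infinite nonabelian
extensions}, Duke Math. J. \textbf{162} (2013).

\bibitem{HLY} Z.~Han, W.~Luo and J.~Yu, \emph{Uniform Mordell--Lang conjecture
for semiabelian varieties}, arXiv:2609.17233.

\bibitem{Hu} N.~Hultberg, \emph{New gap principle for semiabelian varieties
using globally valued fields}, arXiv:2601.04972.

\bibitem{Ku} L.~K\"uhne, \emph{Points of small height on semiabelian
varieties}, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1808.00855.

\bibitem{Ma} D.~Masser, \emph{Small values of the quadratic part of the
N\'eron--Tate height on an abelian variety}, Compositio Math. \textbf{53}
(1984).

\bibitem{Ph} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes
alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986).

\bibitem{Po} B.~Poonen, \emph{Mordell--Lang plus Bogomolov}, Invent. Math.
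\textbf{137} (1999).

\bibitem{Ra} N.~Ratazzi, \emph{Th\'eor\`eme de Dobrowolski--Laurent pour les
extensions ab\'eliennes sur une courbe elliptique \`a multiplication
complexe}, Int. Math. Res. Not. (2004).

\bibitem{Re} G.~R\'emond, \emph{Approximation diophantienne sur les
vari\'et\'es semi-ab\'eliennes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36}
(2003).

\bibitem{Se} J.-P.~Serre, \emph{Corps locaux}, Hermann, 1962.

\bibitem{SUZ} L.~Szpiro, E.~Ullmo and S.~Zhang, \emph{\'Equir\'epartition des
petits points}, Invent. Math. \textbf{127} (1997).

\bibitem{U} E.~Ullmo, \emph{Positivit\'e et discr\'etion des points
alg\'ebriques des courbes}, Ann. of Math. \textbf{147} (1998).

\bibitem{Wi} J.-P.~Wintenberger, \emph{D\'emonstration d'une conjecture de
Lang dans des cas particuliers}, J. Reine Angew. Math. \textbf{553} (2002).

\bibitem{Za} Yu.~Zarhin, \emph{Endomorphisms and torsion of abelian
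varieties}, Duke Math. J. \textbf{54} (1987).

\bibitem{Z98} S.~Zhang, \emph{Equidistribution of small points on abelian
varieties}, Ann. of Math. \textbf{147} (1998).

\bibitem{Z00} S.~Zhang, \emph{Distribution of almost division points}, Duke
Math. J. \textbf{103} (2000).

\end{thebibliography}

\end{document}
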